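\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\dd}{\mathfrak d}
\newcommand{\TT}{\mathbf T}
\newcommand{\EE}{\mathcal E}
\newcommand{\HH}{\mathscr H}
\newcommand{\se}{\mathsf e}
\newcommand{\sh}{\mathsf h}
\newcommand{\sff}{\mathsf f}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\spn}{\mathfrak{sp}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[The positive mass theorem for quaternionic contact manifolds]
{On the positive mass theorem and the Yamabe problem for quaternionic contact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a positive mass theorem for asymptotically flat quaternionic contact (qc) manifolds of dimension $4n+3\geq7$. No conformal flatness is assumed; for odd $n$ we assume a spin condition on the universal cover. The proof is of Witten's type, but the spinor equation is subject to infinitely many solvability conditions. We verify them by means of the boundary complex of the $k$-Cauchy-Fueter complex with $k=n$. As applications, we show that every compact spherical qc manifold with positive Yamabe constant is Kleinian, prove the qc positive mass conjecture of Shi and Wang, and settle the remaining, spherical, case of the qc Yamabe problem. These applications hold for all $n\geq 1$ and need no spin condition.
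\end{abstract}

\maketitle

\section{Introduction}

Quaternionic contact (qc) structures were introduced by Biquard \cite{Biq} as the conformal infinities of quaternion-K\"ahler metrics. They are the quaternionic analogues of conformal structures and of strictly pseudoconvex CR structures, and they have their own Yamabe problem. W.~Wang \cite{W07} proved that the qc Yamabe constant $\lambda(M)$ of a compact qc manifold is at most that of the sphere, and that it is attained when the inequality is strict. Ivanov, Minchev and Vassilev \cite{IMV12} showed that the standard metric is a minimizer on the sphere. Ivanov and Petkov \cite{IP} proved the strict inequality when $M$ is not spherical, that is, not locally equivalent to the sphere. The spherical case was left open. In Riemannian geometry the corresponding case was solved by Schoen \cite{Sch} with the positive mass theorem, and Shi and Wang \cite{SW} formulated a positive mass conjecture for compact spherical qc manifolds.

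In CR geometry, positive mass theorems were proved by Cheng, Malchiodi and Yang \cite{CMY} in dimension $3$ under a condition on the Paneitz operator, by Cheng and Chiu \cite{CC} for spherical spin manifolds of dimension $5$, and by Cheng, Chiu and Yang \cite{CCY} for spherical manifolds of higher dimension. To our knowledge, no positive mass theorem was available in qc geometry. In this paper we prove one without assuming that the manifold is spherical, and we deduce the conjecture of Shi and Wang and the spherical case of the qc Yamabe problem. The main tool is the boundary complex of the $k$-Cauchy-Fueter complex, which W.~Wang \cite{W22} constructed in order to study $k$-regular functions.

\subsection{The positive mass theorem}
A \emph{qc manifold} $(M,g)$ is a connected manifold of dimension $4n+3$ with a distribution $H$ of rank $4n$, a metric $g$ on $H$, and a rank $3$ bundle $\mathcal Q\subset\operatorname{End}H$. Locally, $\mathcal Q$ is spanned by orthogonal almost complex structures $I_1,I_2,I_3=I_1I_2=-I_2I_1$, and $H$ is the common kernel of $1$-forms $\eta_1,\eta_2,\eta_3$ with
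\[
d\eta_s(X,Y)=2g(I_sX,Y),\qquad X,Y\in H.
\]
For $n=1$ we include, as usual, Duchemin's integrability condition \cite{Du} in the definition. Then $M$ has Reeb fields $\xi_1,\xi_2,\xi_3$ and a canonical connection $\nabla$, the \emph{Biquard connection}. We denote its qc scalar curvature by $S$. An \emph{adapted frame} consists of an $\Sp(n)\Sp(1)$-frame $X_1,\dots,X_{4n}$ of $H$ and the corresponding Reeb fields $X_{4n+s}=\xi_s$. It has volume $1$ for the natural volume form $dV$. Put $w_i=1$ for $i\leq4n$, $w_i=2$ for $i>4n$, and $Q=4n+6$.

The flat model $(\HH,g_0)$ is the quaternionic Heisenberg group $\mathbb H^n\times\operatorname{Im}\mathbb H$ with the product
\[
(q,t)(q',t')=(q+q',\,t+t'+2\operatorname{Im}(\overline q q')).
\]
It has a left invariant adapted frame $X_i^0$ and the norm $r=(|q|^4+|t|^2)^{1/4}$. We write $f=O(r^\mu)$ if every derivative $X^0_{i_1}\cdots X^0_{i_l}f$, $l\geq0$, is bounded for large $r$ by a constant times $r^{\mu-w_{i_1}-\dots-w_{i_l}}$.

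An \emph{asymptotically flat end} of $M$ is an open set $N\subset M$, identified with $\{r>R_0\}\subset\HH$, such that $\{r\geq R\}$ is closed in $M$ for $R>R_0$, $S$ is integrable on $N$, and $N$ carries an adapted frame with
\begin{equation}\label{eq:AF}
X_i=X_i^0+\sum_ja_i^jX_j^0,\qquad a_i^j=O(r^{w_j-w_i-\tau}),\qquad \tau>\frac{Q-2}2 .
\end{equation}
For $a,b\leq 4n$ write $\nabla_{X_a}X_b=\Gamma_aX_b$ with $\Gamma_a\in\spn(n)\oplus\spn(1)$, and let $\Gamma_a'$ be the $\spn(n)$-part of $\Gamma_a$. The \emph{mass} of the end, with this frame, is the outward flux
\begin{equation}\label{eq:mass}
m=\lim_{R\to\infty}\int_{\{r=R\}}\mathcal Y\,\lrcorner\, dV,\qquad \mathcal Y=\sum_{a=1}^{4n}\Gamma'_aX_a .
\end{equation}
This is modelled on the expression of the ADM mass by a frame \cite{Bar}. Proposition \ref{prop:mass} shows that the limit exists and has the expected value on conformally flat ends.

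The rest of $M$ need not be compact. We say that $M$ has \emph{bounded geometry} if it has an atlas of charts onto the unit ball $B\subset\mathbb R^{4n+3}$ with the following properties: the charts have bounded overlap; the preimages of $\frac12B$ cover $M$; and each chart carries an adapted frame whose coefficient matrix and its inverse are bounded in every $C^l$ norm, uniformly over the atlas. This is automatic if $M$ is the union of a compact set and finitely many asymptotically flat ends.

\begin{thm}\label{thm:PMT}
Let $(M,g)$ be a qc manifold of dimension $4n+3\geq7$ with bounded geometry, with $S\geq0$, and with an asymptotically flat end of mass $m$. If $n$ is odd, assume that the Stiefel-Whitney class $w_2(\mathcal Q)$ vanishes on the universal cover of $M$. Then $m\geq0$. If $n\geq2$ and $m=0$, then $(M,g)$ is isomorphic to $(\HH,g_0)$.
\end{thm}

We do not treat the case of equality for $n=1$ in this generality, and we do not know whether the condition on $w_2(\mathcal Q)$ can be removed. Neither restriction affects the next two theorems.

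\subsection{Spherical qc manifolds and the qc Yamabe problem}
Let $\nabla u$ be the horizontal gradient and let $\triangle_b=\nabla^*\nabla$ be the SubLaplacian. The qc Yamabe operator and, for compact $M$, the qc Yamabe constant are
\[
L=b_n\triangle_b+S,\qquad \lambda(M)=\inf_{u\neq0}\frac{\int_M(b_n|\nabla u|^2+Su^2)\,dV}{\|u\|^2_{L^p}},\qquad b_n=4\frac{Q+2}{Q-2},\quad p=\frac{2Q}{Q-2}.
\]
Let $(\mathbb S,g_{\mathbb S})$ be the standard qc sphere of dimension $4n+3$. Suppose that $M$ is compact and spherical with $\lambda(M)>0$, and let $G$ be the Green function of $L$ with pole at $x\in M$. A local equivalence with $\mathbb S$, followed by a Cayley transform, identifies a punctured neighborhood of $x$ with a neighborhood of infinity in $\HH$. After multiplying $G$ by a positive constant, we have there
\begin{equation}\label{eq:A}
G^{\frac4{Q-2}}g=u^{\frac4{Q-2}}g_0,\qquad u=1+A\,r^{2-Q}+O(r^{1-Q}).
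\end{equation}
Part (2) of the following theorem is the conjecture of Shi and Wang.

\begin{thm}\label{thm:spherical}
Let $M$ be a compact spherical qc manifold of dimension $4n+3\geq7$ with $\lambda(M)>0$.

(1) The developing map $\widetilde M\to\mathbb S$ is injective. Hence $M=\Omega/\Pi$ for a simply connected domain $\Omega\subset\mathbb S$ and a discrete subgroup $\Pi\subset\mathrm{PSp}(n+1,1)$.

(2) At every point of $M$ we have $A\geq0$, and $A=0$ if and only if $M$ is qc conformal to $\mathbb S$.
\end{thm}

Part (1) is the qc analogue of theorems of Schoen and Yau \cite{SY} and of Cheng, Chiu and Yang \cite{CCY}. Combining it with \cite{IP,IMV12,W07}, we obtain the full solution of the qc Yamabe problem.

\begin{thm}\label{thm:Yamabe}
Let $M$ be a compact qc manifold of dimension $4n+3\geq7$. Then $\lambda(M)<\lambda(\mathbb S)$ unless $M$ is qc conformal to $\mathbb S$. In all cases $\lambda(M)$ is attained by a smooth positive function $u$, and $u^{4/(Q-2)}g$ has constant qc scalar curvature.
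\end{thm}

\subsection{The role of the boundary complex}
The boundary complex of \cite{W22} is built from two tangential operators $\dd^{0'},\dd^{1'}$ on $\wedge^\bullet\mathbb C^{2n}$-valued functions. They anticommute up to a vertical derivative multiplied by a $2$-form $\EE$. When $\EE=0$, the Hodge-Laplacian of the first operator reduces to the SubLaplacian \cite[Section 7]{W22}. On a qc manifold $\EE$ is nondegenerate, but it still annihilates the primitive forms of the middle degree $n$. These forms make up a summand $\Sigma_0$ of the horizontal spinor bundle. On this summand the pair $(\dd^{0'},\dd^{1'})$ is the horizontal Dirac operator $D:\Gamma(\Sigma_0)\to\Gamma(\Sigma_1)$, and
\[
D^*D=\nabla^*\nabla+S/4 .
\]
A similar cancellation of the vertical derivative underlies \cite{CC}. Forms of middle degree were used by Jammes \cite{Jam} for conformally flat Riemannian manifolds.

To run Witten's argument \cite{Wit}, we must solve $D\psi=0$ with $\psi$ constant at infinity. Here $D^*$ has an infinite dimensional kernel, so the invertibility of $D^*D$ is not enough. The missing information comes from the boundary complex with $k=n$. Its operator $\mathscr D_{k-1}$ has two components \cite[Section 4]{W22}. The first gives $D^*$, and the second gives an operator $P$ of third order. The operator $D$ is a part of $\mathscr D_k$, and $\mathscr D_k\mathscr D_{k-1}=0$ yields the identity below. Natural operators are defined in Subsection \ref{sub:natural}.

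\begin{thm}\label{thm:identity}
(1) On qc manifolds there are natural operators $P:\Gamma(\Sigma_1)\to\Gamma(\Sigma_0)$ and $P':\Gamma(\Sigma_0)\to\Gamma(\Sigma_1)$ of order $3$ such that
\begin{equation}\label{eq:identity}
DP=P'D^*.
\end{equation}

(2) On $\HH$, for each constant section $\psi_0$ of $\Sigma_0$ there is a polynomial section $\chi$ of $\Sigma_1$, homogeneous of degree $3$ under the dilations, such that $D^*\chi=0$ and $P\chi=\psi_0$.
\end{thm}

We then argue by duality, as in the extension theorem under the momentum condition in \cite[Section 7]{W22}. In our situation the momentum condition follows from \eqref{eq:identity} and $S\geq0$.

Section 2 collects the facts about the Biquard connection that we use. Section 3 contains the Weitzenb\"ock formula and its relation to the mass. In Section 4 we construct the required part of the boundary complex on an arbitrary qc manifold and prove Theorem \ref{thm:identity}. Theorem \ref{thm:PMT} is proved in Section 5, and Theorems \ref{thm:spherical} and \ref{thm:Yamabe} in Section 6.

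\section{Preliminaries}

\subsection{Notations and the Biquard connection}
Indices range as follows:
\[
a,b,c,d\in\{1,\dots,4n\},\qquad A,B\in\{1,\dots,2n\},\qquad A',B'\in\{0',1'\},\qquad s\in\{1,2,3\}.
\]
The letters $X,Y,Z$ denote horizontal vectors, and $\nabla\psi$ denotes the horizontal covariant derivative of a section $\psi$. We use the following results of \cite{Biq,Du,IMV14,IV}.

\smallskip
(B1) The connection preserves $H$, $g$, $\mathcal Q$, the bundle $V=\operatorname{span}\{\xi_s\}$, and the isomorphism $V\cong\mathcal Q$, $\xi_s\mapsto I_s$. Its torsion satisfies
\[
\Tor(X,Y)=2\sum_sg(I_sX,Y)\xi_s,\qquad \Tor(\xi_s,X)\in H .
\]
The endomorphisms $\Tor(\xi_s,\cdot)$ of $H$ are orthogonal to $\spn(n)\oplus\spn(1)$. They depend linearly and equivariantly on two trace-free symmetric tensors $T^0$ and $U$, which satisfy
\[
T^0(X,Y)+\sum_sT^0(I_sX,I_sY)=0,\qquad U(I_sX,I_sY)=U(X,Y).
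\]

(B2) Write the curvature on $H$ as $R(X,Y)=R'(X,Y)+\sum_s\rho_s(X,Y)I_s$ with $R'(X,Y)\in\spn(n)$. Put
\[
\operatorname{Ric}(X,Y)=\sum_ag(R(X_a,X)Y,X_a),\qquad \sigma_s(X,Y)=\frac1{4n}\sum_ag(R(X_a,I_sX_a)X,Y),
\]
so that $S=\sum_a\operatorname{Ric}(X_a,X_a)$. With $T^0_s(X,Y)=T^0(X,Y)+T^0(I_sX,I_sY)$, one has
\begin{equation}\label{eq:traces}
\begin{split}
\operatorname{Ric}&=(2n+2)T^0+(4n+10)U+\frac S{4n}g,\\
\rho_s(\cdot,I_s\cdot)&=-\frac12T^0_s-2U-\frac S{8n(n+2)}g,\qquad
\sigma_s(\cdot,I_s\cdot)=-\frac{n+2}{2n}T^0_s-\frac S{8n(n+2)}g .
\end{split}
\end{equation}
If $R(X,Y)=0$ for all horizontal $X,Y$, then $(M,g)$ is locally isomorphic to $(\HH,g_0)$.

\smallskip
(B3) Let $\bar g=e^{2w}g=u^{4/(Q-2)}g$. Then
\[
\bar\xi_s=e^{-2w}(\xi_s-I_s\nabla w),\qquad d\bar V=u^pdV,\qquad Lu=\bar Su^{p-1}.
\]
The $\spn(n)$-part of $\bar\nabla_X-\nabla_X$ is $C_X-\sum_sI_sC_XI_s$, where $C_XY=dw(Y)X-g(X,Y)\nabla w$.

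\smallskip
By (B1), the divergence of a horizontal field $X$ with respect to $dV$ is $\dv X=\sum_ag(\nabla_{X_a}X,X_a)$.

\subsection{Complex vector fields $Z_A^{A'}$}
Locally the bundle of adapted frames has a double cover $\mathcal F$ with structure group $\Sp(n)\times\Sp(1)$. It exists globally if $w_2(\mathcal Q)=0$. We identify sections of associated bundles with equivariant functions on $\mathcal F$. The complexifications of $H$ and $V$ are associated to $\mathbb C^{2n}\otimes\mathbb C^2$ and $\odot^2\mathbb C^2$. Thus the connection gives standard complex vector fields $Z_A^{A'}$ and $\TT^{A'B'}=\TT^{B'A'}$ on $\mathcal F$, which act on equivariant functions as covariant derivatives along $H$ and $V$.

Let $\se,\sff,\sh$ be the fundamental vector fields of a standard basis of $\spn(1)_{\mathbb C}$. We normalize so that $[\se,\sff]=\sh$ and
\begin{gather*}
[\sh,Z_A^{0'}]=Z_A^{0'},\quad[\sh,Z_A^{1'}]=-Z_A^{1'},\quad[\se,Z_A^{1'}]=Z_A^{0'},\quad[\se,Z_A^{0'}]=0,\quad[\sff,Z_A^{0'}]=Z_A^{1'},\\
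[\se,\TT^{1'1'}]=2\TT^{0'1'},\qquad[\se,\TT^{0'1'}]=\TT^{0'0'},\qquad[\se,\TT^{0'0'}]=0 .
\end{gather*}
The bracket of two standard fields is given by the torsion and the curvature. By (B1), modulo fields tangent to the fibers of $\mathcal F$, we have
\begin{equation}\label{eq:brackets}
[Z_A^{A'},Z_B^{B'}]\equiv-\varepsilon_{AB}\TT^{A'B'},\qquad[\TT^{A'B'},Z_A^{C'}]\in\operatorname{span}\{Z_B^{0'},Z_B^{1'}\}.
\end{equation}
Here $\varepsilon_{AB}$ is the symplectic form. For a basis $\omega^1,\dots,\omega^{2n}$ dual to that of $\mathbb C^{2n}$, put
\[
\EE=\frac12\sum_{A,B}\varepsilon_{AB}\,\omega^A\wedge\omega^B=\sum_{l=1}^n\omega^l\wedge\omega^{n+l},\qquad \dd^{A'}=\sum_A\omega^A\wedge Z_A^{A'} .
\]
Let $\wedge^j$ be the space of $j$-forms in the $\omega^A$, and let $\wedge^j_\circ$ be its primitive part, which is irreducible under $\Sp(n)$. We have $\wedge^n=\wedge^n_\circ\oplus(\EE\wedge\wedge^{n-2})$, and $\wedge^n_\circ$ is the kernel of $\EE\wedge$ in $\wedge^n$. The maps $\EE\wedge:\wedge^{n-1}\to\wedge^{n+1}$ and $\EE^2\wedge:\wedge^{n-2}\to\wedge^{n+2}$ are bijective. The tensor $T^0$ takes values in $\odot^2\mathbb C^{2n}\otimes\odot^2\mathbb C^2$, and $U$ takes values in $\wedge^2_\circ$.

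\subsection{Natural operators}\label{sub:natural}
Give $\nabla_{X_i}$ the order $w_i$, the $X_k$-component of $\Tor(X_i,X_j)$ the order $w_i+w_j-w_k$, and $R(X_i,X_j)$ the order $w_i+w_j$. A linear differential operator is \emph{natural of order $l$} if its components in adapted frames are universal polynomials, homogeneous of order $l$, in the components of the argument, the torsion, the curvature, and their covariant derivatives. Under bounded geometry, such operators and their formal adjoints have uniformly bounded coefficients in every $C^l$ norm.

\begin{lem}\label{lem:decay}
On an asymptotically flat end, $\Gamma_a=O(r^{-1-\tau})$. If $\mathcal P$ is natural of order $l$, $\mathcal P_0$ is the same operator on $\HH$, and $f=O(r^\mu)$, then
\[
\mathcal Pf=O(r^{\mu-l}),\qquad \mathcal Pf-\mathcal P_0f=O(r^{\mu-l-\tau}).
\]
Moreover, $r^{-1-\tau}$ is square integrable near infinity.
\end{lem}

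\begin{proof}
Write $[X_i,X_j]=\sum c_{ij}^kX_k$. By \eqref{eq:AF}, $c_{ij}^k$ differs from its flat value by $O(r^{w_k-w_i-w_j-\tau})$. By (B1), $\Gamma_a$ is given by Koszul's formula in terms of the $c_{ab}^c$, and the connection matrix along $\xi_s$ is the projection of $(c_{4n+s,a}^b)$ to $\spn(n)\oplus\spn(1)$. So the connection matrix along $X_i$ is $O(r^{-w_i-\tau})$, and the components of torsion and curvature of order $l>0$ are $O(r^{-l-\tau})$. This proves the estimates. The last claim holds because $dV$ is comparable to the Haar measure and $2+2\tau>Q$.
\end{proof}

We also use H\"ormander's theorem in a uniform form. Under bounded geometry, a distribution section with $(\nabla^*\nabla+cS)\psi=0$ in a chart, $c$ a constant, is smooth, and
\begin{equation}\label{eq:hypo}
\|\psi\|_{C^l(\frac12B)}\leq C_l\|\psi\|_{W^{-3,2}(B)}
\end{equation}
with $C_l$ independent of the chart. Indeed, Kohn's proof \cite{Ko} allows matrix coefficients in the horizontal terms of lower order, and its constants depend only on the bounds in the definition of bounded geometry.

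\section{The horizontal Dirac operator and the mass}

\subsection{The Weitzenb\"ock formula}
Under $\Sp(n)\times\Sp(1)$ the spinor module of $\mathbb R^{4n}$ splits as
\[
\bigoplus_{j=0}^n\Sigma_j,\qquad \Sigma_j=\odot^j\mathbb C^2\otimes\wedge_\circ^{n-j}
\]
(see \cite{KSW}). We use the same letters for the associated bundles. They exist globally if $n$ is even or $w_2(\mathcal Q)=0$. Let $\gamma_a$ be Clifford multiplication by $X_a$; it is skew-Hermitian and $\gamma_a^2=-1$. An element $B\in\mathfrak{so}(4n)$ acts by $\pi(B)=\frac14\sum_{c,d} g(BX_c,X_d)\gamma_c\gamma_d$.

Comparing $\Sp(1)$-types, we see that $\gamma_a\Sigma_0\subset\Sigma_1$. Define
\[
D=\sum_a\gamma_a\nabla_{X_a}:\Gamma(\Sigma_0)\longrightarrow\Gamma(\Sigma_1).
\]
A section $\varphi$ of $\Sigma_1$ is a pair of $\wedge^{n-1}_\circ$-valued functions $\varphi^{0'},\varphi^{1'}$ on $\mathcal F$, of $\sh$-weights $1,-1$, with $\se\varphi^{1'}=\varphi^{0'}$ and $\se\varphi^{0'}=0$. The module $\Sigma_1$ occurs once in $\mathbb C^{2n}\otimes\mathbb C^2\otimes\Sigma_0$. By Schur's lemma there are therefore nonzero constants $c',c''$ such that
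\begin{equation}\label{eq:Dd}
\EE\wedge(D\psi)^{A'}=c'\,\dd^{A'}\psi,\qquad D^*\varphi=c''\,(\dd^{0'}\varphi^{1'}-\dd^{1'}\varphi^{0'})_\circ ,
\end{equation}
where $(\cdot)_\circ$ is the primitive part.

\begin{prop}\label{prop:W}
For $\psi\in\Gamma(\Sigma_0)$ let $W(\psi)=\sum_{a\neq b}\operatorname{Re}\langle\psi,\gamma_a\gamma_b\nabla_{X_b}\psi\rangle X_a$. Then
\begin{equation}\label{eq:W}
\dv W(\psi)=|\nabla\psi|^2+\frac S4|\psi|^2-|D\psi|^2 .
\end{equation}
In particular, $D^*D=\nabla^*\nabla+S/4$.
\end{prop}

\begin{proof}
The Clifford relations and the Ricci identity give
\[
\dv W(\psi)=|\nabla\psi|^2-|D\psi|^2+\frac12\sum_{a,b}\operatorname{Re}\big\langle\psi,\gamma_a\gamma_b\big(R(X_a,X_b)-\nabla_{\Tor(X_a,X_b)}\big)\psi\big\rangle .
\]
By (B1), the torsion term is a multiple of $\sum_s\operatorname{Re}\langle\psi,\pi(I_s)\nabla_{\xi_s}\psi\rangle$. It vanishes because $\spn(1)$ acts trivially on $\Sigma_0$.

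It remains to show that the compression $K$ of $\frac12\sum\gamma_a\gamma_bR(X_a,X_b)-S/4$ to $\Sigma_0$ is zero. By Lichnerowicz's computation, this expression vanishes on tensors $R$ that satisfy the first Bianchi identity. Hence it is an equivariant linear function of the cyclic sum of $R$. For the Biquard connection,
\[
\sum_{\rm cyc}R(X,Y)Z=2\sum_{\rm cyc}\sum_sg(I_sX,Y)\Tor(\xi_s,Z).
\]
So $K\in\operatorname{End}(\wedge^n_\circ)$ is an equivariant linear function of $(T^0,U)$.

The tensor $T^0$ does not contribute, since $\Sp(1)$ acts trivially on $\operatorname{End}(\wedge^n_\circ)$. The tensor $U$ does not contribute, since $\wedge^2_\circ$ does not occur in $\operatorname{End}(\wedge^n_\circ)$. To see this, note that the first $n-1$ Dynkin labels of $\wedge^n_\circ$ vanish. By \cite[Theorem 2.1]{PRV}, each constituent of $\operatorname{End}(\wedge^n_\circ)$ then has a nonzero vector of weight zero killed by the first $n-1$ simple root vectors. Such a vector is $\mathrm U(n)$-invariant. But the only $\mathrm U(n)$-invariant elements of $\wedge^2$ are the multiples of $\EE$.
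\end{proof}

\subsection{The mass as a boundary term}
An asymptotically flat end is simply connected, so its frame trivializes $\Sigma_0$ and $\Sigma_1$. Let $\psi_0^1,\dots,\psi_0^\ell$ be an orthonormal basis of constant sections of $\Sigma_0$.

\begin{prop}\label{prop:mass}
(1) There is a constant $\beta=\beta(n)>0$ such that $\sum_iW(\psi_0^i)=\beta\mathcal Y$. The limit \eqref{eq:mass} exists.

(2) Suppose that $g=u^{4/(Q-2)}g_0$ near infinity, where $u=1+Ar^{2-Q}+O(r^{1-Q})$, and that $S$ is integrable. Then the frame $u^{-2/(Q-2)}X_a^0$ satisfies \eqref{eq:AF} with $\tau=Q-2$, and $m=c_nA$ with $c_n>0$.
\end{prop}

\begin{proof}
(1) Consider the invariant bilinear form $(B',B)\mapsto-\sum_i\operatorname{Re}\langle\psi_0^i,\pi(B')\pi(B)\psi_0^i\rangle$ on $\mathfrak{so}(4n)\times\spn(n)$. It vanishes for $B'\perp\spn(n)$, because this complement has no $\Sp(1)$-invariant vectors. It is positive definite on the simple algebra $\spn(n)$. So it is a positive multiple of the Euclidean inner product. For $a\ne b$ we have $\gamma_a\gamma_b=2\pi(B')$, where $B'$ is the infinitesimal rotation taking $X_a$ to $X_b$. Therefore
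\[
\sum_i\operatorname{Re}\langle\psi_0^i,\gamma_a\gamma_b\pi(B)\psi_0^i\rangle=\beta\,g(BX_b,X_a),\qquad B\in\spn(n),
\]
with $\beta>0$. Since $\nabla_{X_b}\psi^i_0=\pi(\Gamma'_b)\psi^i_0$, the first claim follows. By \eqref{eq:W} and Lemma \ref{lem:decay}, $\dv\mathcal Y$ is integrable near infinity, so the limit exists.

(2) The claim on the frame follows from (B3). With $e^{2w}=u^{4/(Q-2)}$, (B3) also gives
\[
\mathcal Y=e^{-2w}\big((1-4n)\nabla w-3\nabla w\big)=-(4n+2)e^{-2w}\nabla w ,
\]
where the gradient is that of $g_0$. Thus $m$ is a positive multiple of the limit of the flat flux of $-u\nabla u$. This limit is $A$ times the flux of $-\nabla r^{2-Q}$ through $\{r=1\}$, which is positive.
\end{proof}

\section{The boundary complex for $k=n$ on a qc manifold}

The complex in \cite{W22} is defined on hypersurfaces of $\mathbb H^{n+1}$, and a general qc manifold is not such a hypersurface. We therefore rebuild the part that we need on the twistor space. This is a form of the Penrose transform, by which the $k$-Cauchy-Fueter complex itself was obtained \cite{Bas,W10}. All arguments in this section are local.

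\subsection{A complex on the twistor space}
The twistor space of $M$ is $\mathcal F/(\Sp(n)\times\mathrm U(1))$. The Biquard connection defines an almost CR structure on it, which is integrable by theorems of Biquard \cite{Biq} and Duchemin \cite{Du}; see also \cite{DIM}. On $\mathcal F$ this says that the complex distribution
\[
\mathcal K=\operatorname{span}\{Z_A^{0'},\TT^{0'0'},\se\}\oplus\spn(n)_{\mathbb C}\oplus\mathbb C\sh
\]
is involutive.

Let $\mathcal A^j_\mu$ be the space of smooth $\Sp(n)$-equivariant functions $F:\mathcal F\to\wedge^j$ with $\sh F=\mu F$, and put $\mathcal C^j_\mu=\mathcal A^j_\mu\oplus\mathcal A^{j-1}_{\mu+1}$.

\begin{prop}\label{prop:complex}
There is a differential $\mathbb D$, with $\mathbb D^2=0$, on the spaces $\mathcal C^j_{j-n-2}\oplus\mathcal C^{j-1}_{j-n-1}$, of the form
\begin{equation}\label{eq:bigD}
\mathbb D(\mathbf a,\mathbf b)=(\partial\mathbf a+\mathcal R\mathbf b,\ \se\mathbf a-\partial\mathbf b),
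\end{equation}
where
\begin{equation}\label{eq:partial}
\begin{split}
\partial(F_1,F_2)&=(\dd^{0'}F_1+\EE\wedge F_2,\ \mathfrak tF_1-\dd^{0'}F_2),\\
\mathcal R(F_1,F_2)&=(\alpha\wedge F_1,\ \alpha'\wedge F_1+\alpha\wedge F_2).
\end{split}
\end{equation}
Here $\mathfrak t-\TT^{0'0'}$ is an algebraic operator, linear in the torsion components of order $2$. The $2$-form $\alpha$ and the $1$-form $\alpha'$ are curvature components of orders $2$ and $3$.
\end{prop}

\begin{proof}
The bundle $\mathbb CT\mathcal F/\mathcal K$ has the frame $Z_A^{1'},\TT^{0'1'},\TT^{1'1'},\sff$. For a section $K$ of $\mathcal K$, let $\nu(K)$ be the trace of the matrix of $[K,\cdot]$ in this frame. By the Jacobi identity, $\nu$ is a closed $1$-form along $\mathcal K$. It vanishes on $\se$ and on $\spn(n)$, and by \eqref{eq:brackets} also on $Z_A^{0'}$. We have $\nu(\sh)=-(2n+4)$, and $\nu(\TT^{0'0'})$ is linear in the torsion components of order $2$.

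Let $d_{\mathcal K}$ be the exterior derivative along $\mathcal K$, and put $\mathbb D=d_{\mathcal K}-\frac12\nu\wedge$. Then $\mathbb D^2=0$. We restrict $\mathbb D$ to the subcomplex of forms $\Theta$ such that both $\Theta$ and $\mathbb D\Theta$ have zero contraction with $\spn(n)_{\mathbb C}\oplus\mathbb C\sh$. (This is the $\overline\partial_b$-complex with values in a square root of the canonical bundle.)

Let $\omega^A,\theta,\zeta$ be dual to $Z_A^{0'},\TT^{0'0'},\se$ and vanish on $\spn(n)_{\mathbb C}\oplus\mathbb C\sh$. Write a $j$-form of the subcomplex as $\mathbf a+\zeta\wedge\mathbf b$, where a pair $(F_1,F_2)$ stands for $F_1+\theta\wedge F_2$. By Cartan's formula, the form is $\Sp(n)$-invariant and has $\sh$-weight $-n-2$. Since $\omega^A,\theta,\zeta$ have weights $-1,-2,-2$, this means that $\mathbf a\in\mathcal C^j_{j-n-2}$ and $\mathbf b\in\mathcal C^{j-1}_{j-n-1}$.

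The field $\se$ commutes with $Z_A^{0'}$ and $\TT^{0'0'}$. So \eqref{eq:brackets} shows that, on the span of $Z_A^{0'},\TT^{0'0'},\se$,
\[
d_{\mathcal K}\theta=\EE,\qquad d_{\mathcal K}\omega^A=\theta\wedge\sum_B\tau^A_B\omega^B,\qquad d_{\mathcal K}\zeta=\alpha+\theta\wedge\alpha' .
\]
Here $\tau^A_B$ are torsion components of order $2$, and $\alpha,\alpha'$ are the $\se$-components of the curvature. The Leibniz rule gives \eqref{eq:bigD} and \eqref{eq:partial}.
\end{proof}

The operator $\partial$ has the same two-component form as the boundary operators of \cite{W22}.

\subsection{Proof of Theorem \ref{thm:identity} (1)}
Let $\langle\cdot\rangle$ denote the average over $\Sp(1)$. In a finite dimensional $\Sp(1)$-module, the operator $\se$ has the following properties:
\begin{itemize}
\item it maps weight $-1$ bijectively onto weight $1$;
\item it maps weight $-2$ bijectively onto the vectors of weight $0$ with zero average;
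\item it maps the vectors of weight $0$ with zero average bijectively onto weight $2$.
\end{itemize}
We write $\se^{-1}$ for the inverse in each case. The functions below are polynomials in components of tensors, so they lie in finite dimensional modules. On them $\langle\cdot\rangle$ and $\se^{-1}$ only recombine the components with constant coefficients. These operations therefore preserve naturality and order.

Let $\varphi\in\Gamma(\Sigma_1)$. Since $\se(\dd^{1'}\varphi^{1'})=\dd^{0'}\varphi^{1'}+\dd^{1'}\varphi^{0'}$, we can write
\begin{equation}\label{eq:FG}
\langle\dd^{0'}\varphi^{1'}\rangle=\tfrac12(\dd^{0'}\varphi^{1'}-\dd^{1'}\varphi^{0'})=F-\EE\wedge G
\end{equation}
with unique $\Sp(1)$-invariant functions $F$ and $G$ valued in $\wedge^n_\circ$ and $\wedge^{n-2}$. By \eqref{eq:Dd}, $F$ is a fixed nonzero multiple of $D^*\varphi$.

Put $\mathbf b=(\varphi^{1'},G)\in\mathcal C^{n-1}_{-1}$ and $\mathbf F=(F,0)$. The components of $\partial\mathbf b$ have weights $0$ and $1$, and the first has average $F$. So we may define
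\[
\mathbf a=\se^{-1}(\partial\mathbf b-\mathbf F)\in\mathcal C^n_{-2},\qquad \mathbf c=(c_1,c_2)=\partial\mathbf a+\mathcal R\mathbf b\in\mathcal C^{n+1}_{-1},
\]
and
\[
\psi=\langle c_2\rangle,\qquad P\varphi=\psi_\circ .
\]
As operators applied to $\varphi$, the components of $\mathbf b$, $\mathbf a$ and $\mathbf c$ have orders $(0,1)$, $(1,2)$ and $(2,3)$. Hence $P$ is natural of order $3$.

By construction $\mathbb D(\mathbf a,\mathbf b)=(\mathbf c,-\mathbf F)$. Applying $\mathbb D$ again gives
\[
\partial\mathbf c=\mathcal R\mathbf F,\qquad \se\mathbf c=-\partial\mathbf F .
\]
As $c_1$ and $c_2$ have weights $-1$ and $0$, the second equation means that $\mathbf c=(0,\psi)-\se^{-1}\partial\mathbf F$. We substitute this into the first equation and obtain
\begin{equation}\label{eq:closed}
(\EE\wedge\psi,\,-\dd^{0'}\psi)=\mathcal R\mathbf F+\partial\se^{-1}\partial\mathbf F .
\end{equation}

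The form $\psi-\psi_\circ$ is determined algebraically by $\EE\wedge\psi$. So the first component of \eqref{eq:closed} expresses $\psi-\psi_\circ$ as a natural operator of order $2$ applied to $F$. The second component then expresses $\dd^{0'}\psi_\circ$, and hence $\dd^{1'}\psi_\circ=\sff\,\dd^{0'}\psi_\circ$, by natural expressions of order $3$ in $F$. Apply the inverse of $\EE\wedge$ to these expressions and project onto the type $\Sigma_1$. By \eqref{eq:Dd}, the result is a natural operator $P'$ of order $3$ with $DP\varphi=P'D^*\varphi$. \qed

\subsection{Proof of Theorem \ref{thm:identity} (2)}
On $\HH$ we have $\mathfrak t=\TT^{0'0'}$ and $\mathcal R=0$. By applying $\se$, one checks that
\[
\mathbf a=\big(\tfrac12\dd^{1'}\varphi^{1'},\ \TT^{0'1'}\varphi^{1'}-\tfrac12\TT^{1'1'}\varphi^{0'}-\dd^{1'}G\big).
\]
If $F=0$, then $c_2=\psi$, and $\psi$ is primitive by \eqref{eq:closed}. So in this case
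\begin{equation}\label{eq:flatP}
P\varphi=\tfrac12\TT^{0'0'}\dd^{1'}\varphi^{1'}-\TT^{0'1'}\dd^{0'}\varphi^{1'}+\tfrac12\TT^{1'1'}\dd^{0'}\varphi^{0'}+\dd^{0'}\dd^{1'}G .
\end{equation}

We now work in the left invariant frame, which is parallel. The constants $P\chi$, for homogeneous cubic $\chi$ with $D^*\chi=0$, form an $\Sp(n)$-invariant subspace of the irreducible module $\wedge^n_\circ$. It suffices to find one that is not zero. Let $x^A,y^A,z$ be the complex exponential coordinates dual to $Z_A^{0'},Z_A^{1'},\TT^{0'0'}$. Then
\[
\dd^{0'}x^A=\dd^{1'}y^A=\omega^A,\qquad \dd^{1'}x^A=\dd^{0'}y^A=\dd^{1'}z=0,\qquad \dd^{0'}z=\tfrac12\sum_{A,B}\varepsilon_{AB}x^B\omega^A .
\]

\emph{The case $n\geq2$.} Let $\Xi=\omega^3\wedge\dots\wedge\omega^n$, with $\Xi=1$ if $n=2$, and take
\[
\chi^{0'}=x^1(y^2)^2\,\omega^{n+2}\wedge\Xi,\qquad\chi^{1'}=-(x^1)^2y^2\,\omega^{n+1}\wedge\Xi .
\]
Both forms are primitive, and
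\[
\tfrac12(\dd^{0'}\chi^{1'}-\dd^{1'}\chi^{0'})=-x^1y^2(\omega^1\wedge\omega^{n+1}+\omega^2\wedge\omega^{n+2})\wedge\Xi=-\EE\wedge x^1y^2\,\Xi .
\]
Thus $F=0$ and $G=x^1y^2\,\Xi$. Formula \eqref{eq:flatP} gives $P\chi=\dd^{0'}\dd^{1'}G=\omega^1\wedge\dots\wedge\omega^n\neq0$.

\emph{The case $n=1$.} Here $G=0$. Take
\[
\chi^{0'}=\tfrac12x^2(y^1)^2,\qquad\chi^{1'}=(z+\tfrac12x^1x^2)\,y^1 .
\]
Then $\dd^{0'}\chi^{1'}=x^2y^1\omega^1=\dd^{1'}\chi^{0'}$, so $F=0$. Formula \eqref{eq:flatP} gives $P\chi=\frac12\omega^1\neq0$. \qed

\section{The positive mass theorem}

Let $M$ be as in Theorem \ref{thm:PMT}. The universal cover has bounded geometry, and the end $N$ lifts to it with the same mass. We replace $M$ by its universal cover, so that $\Sigma_0$ and $\Sigma_1$ are globally defined. Fix a cut-off function $\vartheta$ supported far out in $N$ and equal to $1$ for large $r$.

\subsection{The momentum condition}

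\begin{lem}\label{lem:momentum}
If $\varphi\in L^2(M,\Sigma_1)$ and $D^*\varphi=0$ in the sense of distributions, then $P'^*\varphi=0$.
\end{lem}

\begin{proof}
Put $\psi=P'^*\varphi$. The formal adjoint of \eqref{eq:identity} is $DP'^*=P^*D^*$, so $D\psi=0$. Hence $(\nabla^*\nabla+S/4)\psi=0$ by Proposition \ref{prop:W}. By \eqref{eq:hypo}, $\psi$ is smooth and $\|\psi\|_{L^2(\frac12B)}\leq C\|\varphi\|_{L^2(B)}$ in each chart. Summing the squares over the atlas gives $\psi\in L^2$.

Bounded geometry implies that the Riemannian metric $g+\sum\eta_s^2$ is complete. So there are compactly supported functions $\kappa_j$, eventually equal to $1$ on each compact set, with $\sup|\nabla\kappa_j|\to0$. Since $S\geq0$, \eqref{eq:W} gives
\[
\int_M|\nabla(\kappa_j\psi)|^2dV\leq\int_M|D(\kappa_j\psi)|^2dV=\int_M|\nabla\kappa_j|^2|\psi|^2dV\longrightarrow0 .
\]
Thus $\nabla\psi=0$, and $|\psi|$ is constant by Chow's theorem. As $M$ has infinite volume, $\psi=0$.
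\end{proof}

\begin{prop}\label{prop:solve}
For each constant section $\psi_0$ of $\Sigma_0$ on $N$, the section $D(\vartheta\psi_0)$ lies in the $L^2$-closure $\mathcal I$ of $D\,C_0^\infty(M,\Sigma_0)$.
\end{prop}

\begin{proof}
Every $\varphi\perp\mathcal I$ satisfies $D^*\varphi=0$. By Lemma \ref{lem:momentum} it is orthogonal to $P'C_0^\infty(M,\Sigma_0)$. Hence
\begin{equation}\label{eq:inclusion}
P'C_0^\infty(M,\Sigma_0)\subset\mathcal I .
\end{equation}
Take $\chi$ from Theorem \ref{thm:identity} (2), and put
\[
f_1=D^*(\vartheta\chi),\qquad f_2=P(\vartheta\chi)-\vartheta\psi_0 .
\]
These sections are supported in $N$. By Lemma \ref{lem:decay}, $f_1=O(r^{2-\tau})$ and $f_2=O(r^{-\tau})$. By \eqref{eq:identity},
\[
D(\vartheta\psi_0)=P'f_1-Df_2 .
\]
Let $\kappa_R=\kappa(r/R)$, where $\kappa$ is smooth, $\kappa=1$ on $[0,1]$ and $\kappa=0$ on $[2,\infty)$. By \eqref{eq:inclusion}, $P'(\kappa_Rf_1)-D(\kappa_Rf_2)$ belongs to $\mathcal I$. Its difference from $D(\vartheta\psi_0)$ is supported in $\{r\geq R\}$. By Lemma \ref{lem:decay}, this difference is bounded by $Cr^{-1-\tau}$ with $C$ independent of $R$. So it tends to $0$ in $L^2$ as $R\to\infty$.
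\end{proof}

\subsection{Proof of Theorem \ref{thm:PMT}: the inequality}
By Proposition \ref{prop:solve}, there are $v_j^i\in C_0^\infty(M,\Sigma_0)$ such that the sections $\psi_j^i=\vartheta\psi_0^i-v_j^i$ satisfy $\|D\psi_j^i\|_{L^2}\to0$ as $j\to\infty$. Each $\psi^i_j$ equals $\psi_0^i$ for large $r$, and its support meets $M\setminus N$ in a compact set. Integrating \eqref{eq:W} and using Proposition \ref{prop:mass} (1), we get
\begin{equation}\label{eq:Witten}
\beta m=\sum_{i=1}^\ell\int_M\Big(|\nabla\psi_j^i|^2+\frac S4|\psi_j^i|^2\Big)dV-\sum_{i=1}^\ell\|D\psi_j^i\|_{L^2}^2 .
\end{equation}
Letting $j\to\infty$ gives $m\geq0$. \qed

\subsection{Proof of Theorem \ref{thm:PMT}: the case of equality}
We first record a Hardy inequality. Let $q_a$ be the real coordinates on $\mathbb H^n$ with $X_a^0q_b=\delta_{ab}$. On $\HH$, the field $r^{-2}\sum q_aX_a^0$ has divergence $(4n-2|q|^4r^{-4})r^{-2}\geq2r^{-2}$. By \eqref{eq:AF}, the horizontal field $E=r^{-2}\sum q_aX_a$ satisfies $\dv E\geq r^{-2}$ and $|E|\leq C/r$ for large $r$. Integration by parts in $\int|f|^2\dv E\,dV$ gives
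\begin{equation}\label{eq:Hardy}
\|f/r\|_{L^2}\leq C\|\nabla f\|_{L^2}
\end{equation}
for sections $f$ with compact support in that region. We may assume that the region contains $\operatorname{supp}\vartheta$.

Suppose that $m=0$, and write $\Psi_j=(\psi_j^1,\dots,\psi_j^\ell)$ for $j\geq0$. By \eqref{eq:Witten}, $\|\nabla\Psi_j\|_{L^2}\to0$ and $\int S|\Psi_j|^2dV\to0$. Let $t_j$ be the $L^2$ norm of $\Psi_j$ on $\operatorname{supp}d\vartheta$. By \eqref{eq:Hardy},
\[
\|\vartheta(\Psi_j-\Psi_0)/r\|_{L^2}\leq C(1+t_j).
\]
By the subelliptic Poincar\'e inequality and Rellich theorem, a subsequence of $\Psi_j/(1+t_j)$ converges in $L^2_{\rm loc}(M)$. The limit is annihilated by $\nabla$, so it is smooth and has constant length.

If $t_j\to\infty$, this limit is nonzero, and its quotient by $r$ is square integrable near infinity. This is impossible because $Q>2$. So a subsequence of $\Psi_j$ itself converges to some $\Psi$ with $\nabla\Psi=0$ and $\vartheta(\Psi-\Psi_0)/r\in L^2$. The Gram matrix of $\Psi$ is constant, and the last condition forces it to be the identity. Thus $\Psi$ is a frame of $\Sigma_0$, and $S\equiv0$.

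The Ricci identity now gives $R(X,Y)\Psi=\nabla_{\Tor(X,Y)}\Psi$. Since $\spn(n)$ acts faithfully on $\Sigma_0$, it follows that
\[
R'(X,Y)=\sum_sg(I_sX,Y)B_s\qquad\text{for some }B_s\in\spn(n).
\]
By \eqref{eq:traces} and $S=0$, we have $\sum_a\rho_t(X_a,I_sX_a)=0$ for all $s,t$. Hence $\sigma_s(X,Y)=g(B_sX,Y)$. Using \eqref{eq:traces} and $\sum_sT^0_s=2T^0$, we find
\[
\operatorname{Ric}(X,Y)=-\sum_s\sigma_s(Y,I_sX)-\sum_s\rho_s(X,I_sY)=\frac{2n+2}nT^0(X,Y)+6U(X,Y).
\]
For $n\geq2$, comparison with the first formula in \eqref{eq:traces} gives $T^0=U=0$. Then $\rho_s=\sigma_s=0$, so $R(X,Y)=0$ for all horizontal $X,Y$.

By (B2), $M$ is locally isomorphic to $(\HH,g_0)$. Being complete and simply connected, it is globally isomorphic to it. Finally, $\HH$ has only one end, while each sheet of the universal covering contains a lift of $N$. So the original manifold was already simply connected. \qed

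\section{Spherical qc manifolds and the qc Yamabe problem}

Let $M$ be compact and spherical with $\lambda(M)>0$. After a conformal change by the first eigenfunction of $L$, we may assume that $S>0$. By the qc Liouville theorem there is a developing map $\Phi:\widetilde M\to\mathbb S$, which is a local qc conformal diffeomorphism, equivariant under a homomorphism $\pi_1(M)\to\mathrm{PSp}(n+1,1)$ (see \cite{SW}). The bundle $\mathcal Q$ is trivial on $\mathbb S$, and hence on $\widetilde M$.

\subsection{Proof of Theorem \ref{thm:spherical}}
We compare two Green functions, following Schoen and Yau \cite{SY}. For the relation between this argument and positive mass theorems with additional ends, see \cite{LUY}.

Fix $x\in\widetilde M$ and let $\mathcal Z=\Phi^{-1}(\Phi(x))$, a discrete set. Let $\mathcal C:\mathbb S\setminus\{\Phi(x)\}\to\HH$ be a Cayley transform, and define $\overline G>0$ on $\widetilde M\setminus\mathcal Z$ by
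\[
\overline G^{\frac4{Q-2}}g=(\mathcal C\circ\Phi)^*g_0 .
\]
Then $L\overline G=0$, and $\overline G\to+\infty$ at each point of $\mathcal Z$. Under $\mathcal C$, the metric $g_{\mathbb S}$ is a constant multiple of $((1+|q|^2)^2+|t|^2)^{-1}g_0$. Consequently there is $c>0$ such that every function $f$ smooth near $x$ satisfies
\begin{equation}\label{eq:expand}
f/\overline G=c\,f(x)\,r^{2-Q}+O(r^{1-Q})
\end{equation}
in the coordinates $\mathcal C\circ\Phi$. The bounds on derivatives hold because the inversion of $\HH$ reverses the dilations.

Let $\kappa$ be a cut-off function equal to $1$ near $x$, whose support contains no other point of $\mathcal Z$. The function $L(\kappa\overline G)$ extends by zero across $x$ to an element of $C_0^\infty(\widetilde M)$. Since $\inf S>0$, it equals $Lf$ for some smooth $f\in L^2(\widetilde M)$. Put $\widetilde G=\kappa\overline G-f$. Then $L\widetilde G=0$ off $x$, and by \eqref{eq:hypo}, $\widetilde G$ tends to $0$ at infinity together with all its derivatives.

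The function $v=\overline G-\widetilde G$ extends smoothly across $x$, solves $Lv=0$, and tends to $+\infty$ at the other points of $\mathcal Z$. Since $S>0$, a solution of $Lu=0$ cannot have a negative minimum. Hence $\widetilde G\geq0$ and $v\geq0$.

For $\epsilon>0$ consider the metric
\[
g_\epsilon=(\widetilde G+\epsilon)^{\frac4{Q-2}}g\qquad\text{on }\widetilde M\setminus\{x\}.
\]
Its qc scalar curvature is $\epsilon S(\widetilde G+\epsilon)^{1-p}>0$. Near $x$ this is $O(r^{-Q-2})$, hence integrable. By \eqref{eq:expand}, near $x$ we have $g_\epsilon=u^{4/(Q-2)}g_0$ with
\[
u=1+\frac{\epsilon-v}{\overline G}=1+c\,(\epsilon-v(x))\,r^{2-Q}+O(r^{1-Q}).
\]
Away from $x$, the factor $\widetilde G+\epsilon$ is at least $\epsilon$ and is bounded with all its derivatives. So $g_\epsilon$ has bounded geometry and an asymptotically flat end. Theorem \ref{thm:PMT} and Proposition \ref{prop:mass} (2) give $v(x)\leq\epsilon$.

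Thus $v(x)=0$, and $v\equiv0$ by Bony's strong maximum principle \cite{Bo}. It follows that $\mathcal Z=\{x\}$. As $x$ was arbitrary, $\Phi$ is injective. This proves (1).

For (2), lift the Green function $G$ of $M$ to $\widetilde M$, normalized so that $G-\overline G$ is smooth near $x$. By \eqref{eq:expand}, $A=c\,(G-\overline G)(x)$. Now $G>0$, and $\overline G=\widetilde G$ tends to $0$ at infinity. So $G-\overline G\geq0$ as above, and $A\geq0$. If $A=0$, then $G=\overline G$ by the strong maximum principle. In that case the lift of $G$ has only one pole, so $M$ is simply connected and $\Phi$ is a diffeomorphism onto $\mathbb S$. Conversely, $G=\overline G$ on $\mathbb S$. \qed

\subsection{Proof of Theorem \ref{thm:Yamabe}}
We use three known results.
\begin{itemize}
\item If $\lambda(M)<\lambda(\mathbb S)$, then $\lambda(M)$ is attained by a smooth positive function \cite{W07}.
\item If $M$ is not spherical, then $\lambda(M)<\lambda(\mathbb S)$ \cite{IP}.
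\item The constants are minimizers on $\mathbb S$ \cite{IMV12}. Thus $\lambda(\mathbb S)=S_0\operatorname{vol}(\mathbb S)^{2/Q}$, where $S_0>0$ is the qc scalar curvature of $g_{\mathbb S}$.
\end{itemize}
It remains to prove the strict inequality when $M$ is spherical, $\lambda(M)>0$, and $\Pi=\pi_1(M)$ is not trivial. We adapt Aubin's argument for coverings (cf. \cite{AN}).

Define $u_1>0$ on $\widetilde M$ by $u_1^{4/(Q-2)}g=\Phi^*g_{\mathbb S}$, and put $u_\gamma=u_1\circ\gamma$ for $\gamma\in\Pi$. Then $Lu_\gamma=S_0u_\gamma^{p-1}$. The function $u=(\sum_\gamma u_\gamma^p)^{1/p}$ descends to $M$. Because $\Phi$ is injective,
\begin{equation}\label{eq:vol}
\int_Mu^p\,dV=\int_{\widetilde M}u_1^p\,dV\leq\operatorname{vol}(\mathbb S).
\end{equation}

For a finite nonempty set $J\subset\Pi$ let $u_J=(\sum_{\gamma\in J}u_\gamma^p)^{1/p}$. The $\ell^p$ norm is convex and homogeneous of degree one, so $Lu_J\leq\sum_{\gamma\in J}(u_\gamma/u_J)^{p-1}Lu_\gamma$. Multiply by $\kappa u_J$, where $0\leq\kappa\in C_0^\infty(\widetilde M)$, and integrate by parts:
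\[
\int\kappa\,(b_n|\nabla u_J|^2+Su_J^2)\,dV+\frac{b_n}2\int u_J^2\,\triangle_b\kappa\,dV\leq S_0\int\kappa\sum_{\gamma\in J}u_\gamma^p\Big(\frac{u_\gamma}{u_J}\Big)^{p-2}dV .
\]
The integrand on the right is at most $\kappa u^p$. Hence $\nabla u_J$ is locally bounded in $L^2$, and $\nabla u\in L^2(M)$.

Now choose $\kappa$ with $\sum_\gamma\kappa\circ\gamma=1$. Then $\int u^2\triangle_b\kappa\,dV=0$, since $u$ is invariant. Let $J$ increase to $\Pi$. Lower semicontinuity and dominated convergence give
\[
\int_M(b_n|\nabla u|^2+Su^2)\,dV\leq S_0\int_M\sum_\gamma u_\gamma^p\Big(\frac{u_\gamma}u\Big)^{p-2}dV<S_0\int_Mu^p\,dV .
\]
The last inequality is strict because $\Pi$ is not trivial, so that $u_\gamma<u$ everywhere. Together with \eqref{eq:vol}, this yields
\[
\lambda(M)<S_0\Big(\int_Mu^p\,dV\Big)^{2/Q}\leq\lambda(\mathbb S),
\]
and the theorem is proved. \qed

\end{document}
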